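\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Cok}{Cok}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tors}{\mbox{-}\mathrm{tors}}
\newcommand{\fmod}{\mbox{-}\mathrm{mod}}
\newcommand{\proj}{\mbox{-}\mathrm{proj}}

\begin{document}

\title{Hereditary categories and B\'ezout domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an essentially small abelian category over a field is hereditary if and only if it is equivalent to the category of finitely presented torsion modules over a noncommutative B\'ezout domain. No finiteness condition is imposed, and the domain can be chosen simple. Consequently, the essentially small hereditary triangulated categories over a field are precisely the categories of perfect complexes with torsion cohomology over such domains. In particular, every hereditary length category over a field is the category of all finite length modules over a simple principal ideal domain.
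\end{abstract}

\maketitle

\section{Introduction}

An abelian category is \emph{hereditary} if its $\Ext^2$ vanishes. Under finiteness conditions, such categories have been classified over an algebraically closed field. Happel \cite{Hap} treats the Ext-finite ones with a tilting object. Reiten and Van den Bergh \cite{RV} and van Roosmalen \cite{vR} treat the Ext-finite ones with Serre duality which are noetherian and numerically finite, respectively. The answers are given in terms of quivers and curves.

Chen and Ringel \cite{CR} characterize the corresponding \emph{hereditary triangulated categories} without such conditions, and Hubery \cite{Hu} shows that each of them is triangle equivalent to the bounded derived category of a hereditary abelian category. These results leave open what an arbitrary hereditary abelian category looks like. It need not have a nonzero projective, injective or indecomposable object. It need not even embed, with the same extension groups, into the module category of a hereditary ring; see Example \ref{exm:sharp}.

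We show that over a field, one classical construction yields all of them. A \emph{B\'ezout domain} is a domain $R$, not necessarily commutative, whose finitely generated left ideals and finitely generated right ideals are principal. Its finitely presented torsion left modules form a hereditary abelian category $R\tors$. Our main result, Theorem \ref{thm:A}, is the converse: \emph{for any field $k$ and any essentially small $k$-linear hereditary abelian category $\cH$, there is a $k$-algebra $R$, which is a simple B\'ezout domain, with a $k$-linear equivalence}
\[
\cH\simeq R\tors.
\]
Theorem \ref{thm:B} is the triangulated form: each essentially small $k$-linear hereditary triangulated category is the kernel of the functor $\mathbf{K}^b(R\proj)\rightarrow \mathbf{D}^b(Q\fmod)$ for such a domain $R$ with its skew field of fractions $Q$. These are representation theorems and not lists of isomorphism types: the ring $R$ comes from an infinite construction and is not canonical.

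For length categories, the result determines which categories occur as the finite length modules over a principal ideal domain that is a $k$-algebra. The closest earlier results known to us concern particular categories. Cozzens \cite{Coz} and Osofsky \cite{Os} construct simple principal ideal domains, other than skew fields, whose finite length modules are semisimple. Using rings of this kind, Schmidmeier \cite{Sm} realizes the module category of any elementary algebra over a finite field as the finite length modules over a non-artinian noetherian ring, which in general is not a domain. Smertnig \cite{Sme} prescribes the class group of a simple Dedekind domain.

The ring is built from operators on one large ind-object $E$. We arrange that each nonzero operator is an epimorphism whose kernel lies in the given category, and that there are enough operators to see every object and every morphism. The model is the action of $\mathbb{Z}$ on $\mathbb{Q}/\mathbb{Z}$. We borrow the description of rational expressions by linear matrices from the theory of Cohn \cite{Co} and Schofield \cite{Sch}, and the notion of stability from King \cite{Ki}. Universal extensions are used as in Bongartz's lemma \cite{Bo} and in Ringel's study of divisible modules \cite{Rin}. We prove what we need of these methods.

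Section 2 collects facts on ind-objects and on matrix pencils. The object $E$ is constructed in Section 3; see Theorem \ref{thm:E}. In Section 4 we extract the ring from it. Section 5 contains the two main theorems, their applications, and two examples showing their limits.

Throughout, $k$ is an arbitrary field, unadorned tensor products are over $k$, and $V^*$ is the dual of a vector space $V$.

\section{Admissible objects and pencils}

In this section, we introduce a class of ind-objects on which $\Ext^2$ is under control, and we prove two elementary facts on pencils.

\subsection{Admissible objects}

In Sections 2--4, we fix a nonzero essentially small $k$-linear hereditary abelian category $\cA$, and write $\cG$ for its category of ind-objects. We use the following facts; see \cite[Section 8.6 and Theorem 15.3.1]{KS}.
\begin{enumerate}
\item[(I1)] $\cG$ is a $k$-linear Grothendieck category, which contains $\cA$ as a full subcategory closed under kernels, cokernels and extensions.
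\item[(I2)] For $X\in\cA$, the functor $\Hom_\cG(X,-)$ commutes with filtered colimits.
\item[(I3)] For $X,Y\in\cA$, we have $\Ext^n_\cG(X,Y)=\Ext^n_\cA(X,Y)$ for all $n$.
\end{enumerate}
An object of $\cG$ is called \emph{coherent} if it is isomorphic to an object of $\cA$. We call $C\in\cG$ \emph{admissible} provided that the following conditions hold:
\begin{enumerate}
\item[(A1)] each morphism from a coherent object to $C$ has a coherent kernel, and thus a coherent image;
\item[(A2)] $\Ext^2_\cG(C/X,Y)=0$ for all coherent objects $X\subseteq C$ and $Y$.
\end{enumerate}
By (I1) and (I3), coherent objects are admissible. This is the only place in the construction where we use that $\cA$ is hereditary.

\begin{lem}\label{lem:adm}
Admissible objects have the following properties.
\begin{enumerate}
\item A morphism from a coherent object to an admissible object has an admissible cokernel.
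\item Extensions and coproducts of admissible objects are admissible.
\item Let $C$ be the union of a chain $0=C_0\subseteq C_1\subseteq\cdots$ with each $C_{n+1}/C_n$ admissible. Then $C$ is admissible.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The cokernel has the form $C/X$ with $C$ admissible and $X$ coherent. Let $Z\rightarrow C/X$ be a morphism with $Z$ coherent. Its pullback $Z'\rightarrow C$ has the same kernel, and $Z'$ is an extension of $Z$ by $X$. This gives (A1). Coherent subobjects of $C/X$ have coherent preimages in $C$, which gives (A2).

(2) Let $0\rightarrow C'\rightarrow C\rightarrow C''\rightarrow 0$ be exact with admissible end terms, and let $Z\rightarrow C$ be a morphism with $Z$ coherent. The kernel $Z'$ of $Z\rightarrow C''$ is coherent, hence so is the kernel of $Z'\rightarrow C'$. This is (A1). For a coherent $X\subseteq C$, both $X\cap C'$ and the image $X''$ of $X$ in $C''$ are coherent. Since $C/X$ is an extension of $C''/X''$ by $C'/(X\cap C')$, we obtain (A2). The case of coproducts follows, because a morphism from a coherent object factors through a finite subsum, and $\Ext^2_\cG(-,Y)$ sends coproducts to products.

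(3) Each $C_n$ is admissible, so (A1) follows from (I2). For (A2), we use the argument of Eklof's lemma \cite{Ek}. After renumbering, we may assume $X\subseteq C_1$. Put $L_n=C_n/X$ for $n\geq 1$. Embed $Y$ into an injective object with cokernel $Y'$. Then $\Ext^2_\cG(-,Y)=\Ext^1_\cG(-,Y')$ vanishes on $L_n$ and on $L_{n+1}/L_n$. In particular, the maps $\Hom_\cG(L_{n+1},Y')\rightarrow\Hom_\cG(L_n,Y')$ are surjective. So $\Hom_\cG(-,Y')$ turns the first morphism in the standard exact sequence
\[
0\longrightarrow\bigoplus_n L_n\longrightarrow\bigoplus_n L_n\longrightarrow C/X\longrightarrow 0
\]
into a surjection. It follows that $\Ext^1_\cG(C/X,Y')=0$.
\end{proof}

Let $\Delta$ be a finite dimensional division algebra over $k$. A \emph{$\Delta$-object} is an object $Y\in\cG$ with a $k$-algebra homomorphism $\Delta\rightarrow\End_\cG(Y)$. These form a Grothendieck category, whose extension groups are denoted by $\Ext^n_\Delta$. For a right $\Delta$-space $L$, the object $L\otimes_\Delta Y$ is a coproduct of copies of $Y$, and this construction is exact in both variables.

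The forgetful functor to $\cG$ is exact, and has the exact right adjoint $\Hom_k(\Delta,-)$. A $\Delta$-object $K$ is \emph{relatively injective} if it is a direct summand of $\Hom_k(\Delta,Z)$ for some $Z\in\cG$. Equivalently, the unit $K\rightarrow\Hom_k(\Delta,K)$, which is always a monomorphism, splits. This is automatic if $\Delta=k$ or $K=0$. The adjunction gives $\Ext^2_\Delta(C,\Hom_k(\Delta,K))=\Ext^2_\cG(C,K)$. Therefore we have
\begin{equation}\label{equ:van}
\Ext^2_\Delta(C,K)=0
\end{equation}
whenever $C$ is admissible in $\cG$, and $K$ is coherent and relatively injective.

\subsection{Pencils}

Let $W$ be a vector space of arbitrary dimension. A \emph{pencil} over $W$ is a linear map $\sigma\colon V\rightarrow U\otimes W$ with $V$ and $U$ finite dimensional; we write $\sigma=(V,U)$. After choosing bases, it is a matrix with entries in $W$, with $\dim U$ rows and $\dim V$ columns. A morphism from $\sigma$ to $\tau=(V',U')$ is a pair of linear maps $f\colon V\rightarrow V'$ and $g\colon U\rightarrow U'$ with $\tau f=(g\otimes W)\sigma$. Pencils form a Hom-finite abelian category.

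The \emph{defect} $\delta(\sigma)=\dim V-\dim U$ is additive on exact sequences. A pencil $\sigma$ of defect zero is \emph{semistable} if $\delta(\rho)\leq 0$ for all subpencils $\rho$. It is \emph{stable} if it is nonzero and $\delta(\rho)<0$ for all proper nonzero subpencils $\rho$. For instance, a nonzero element of $W$ is a stable pencil of size one. These notions do not change when $W$ is enlarged.

By additivity, extensions of semistable pencils are semistable, and each semistable pencil has a finite filtration with stable factors. The image and the kernel of a morphism between semistable pencils have defect zero. Hence a nonzero morphism between stable pencils is invertible. In particular, $\Delta_\sigma=\End(\sigma)$ is a finite dimensional division algebra for $\sigma$ stable.

The next two lemmas make a rectangular matrix square, by deleting rows and by adding a row.

\begin{lem}\label{lem:delete}
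Let $\rho=(V,U)$ be a pencil all of whose subpencils have defect at most zero. Then there is a subspace $U'\subseteq U$ such that the quotient pencil $(V,U/U')$ is semistable.
\end{lem}

\begin{proof}
We use induction on $\dim U-\dim V$, and may assume that this number is positive. The subpencils of defect zero are closed under sums, since $\delta(\rho_1+\rho_2)+\delta(\rho_1\cap\rho_2)=\delta(\rho_1)+\delta(\rho_2)$. Let $(V_1,U_1)$ be the largest one. As $\dim U_1\leq\dim V<\dim U$, there is a vector $u\in U\setminus U_1$. Each subpencil containing $u$ has negative defect. Hence $(V,U/ku)$ satisfies the hypothesis again.
\end{proof}

\begin{lem}\label{lem:add}
Each pencil over $W$ of positive defect has a subpencil $\rho$ of defect one, say with $n$ columns, having the following property. If $t_1,\dots,t_n$ are elements of a space $W'\supseteq W$ which are linearly independent modulo $W$, then adding the row $(t_1,\dots,t_n)$ to $\rho$ yields a stable pencil over $W'$.
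\end{lem}

\begin{proof}
Take $\rho=(V,U)$ minimal among the subpencils of positive defect. Its defect is one, since otherwise we could delete a column. Let $\sigma=(V,U\oplus ke)$ be the enlarged pencil, and let $(V',U')$ be a proper nonzero subpencil. If $V'=0$, its defect is negative. If $V'\neq0$, the independence of the $t_i$ forces $e\in U'$. Then $(V',U'/ke)$ is a proper subpencil of $\rho$, so that $\dim V'\leq\dim U'-1$.
\end{proof}

\section{Divisible representations}

In this section, we construct an object on which all semistable pencils act by epimorphisms with coherent kernels. We alternate two operations: one adjoins operators with prescribed behavior, and the other removes cokernels.

\subsection{Adjoining operators}

A \emph{representation} $M$ of a vector space $W$ consists of two objects $M_0,M_1\in\cG$ and a morphism $W\otimes M_0\rightarrow M_1$. So each $w\in W$ acts as a morphism $M_0\rightarrow M_1$. Representations form an abelian category, in which kernels and colimits are computed componentwise. A pencil $\sigma=(V,U)$ induces a morphism
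\[
\sigma(M)\colon V\otimes M_0\longrightarrow U\otimes M_1,
\]
whose kernel and cokernel are denoted by $K_\sigma(M)$ and $C_\sigma(M)$. A short exact sequence of representations, or of pencils, gives a six-term exact sequence of these objects by the snake lemma. If $\sigma$ is stable, then $\sigma(M)$ is a morphism of $\Delta_\sigma$-objects.

We call $M$ \emph{admissible} provided that $M_0$ and $M_1$ are admissible, and that for each stable pencil $\sigma$, the object $K_\sigma(M)$ is coherent and $C_\sigma(M)$ is admissible. We call it \emph{divisible} if in addition $C_\sigma(M)=0$ and $K_\sigma(M)$ is relatively injective for each stable $\sigma$. In that case, $\sigma(M)$ is an epimorphism with coherent kernel for each semistable $\sigma$, as one sees from a filtration with stable factors.

Let $M$ be a divisible representation of $W$, and let $T$ be a set. For each $t\in T$, suppose given a coherent subobject $X_t\subseteq M_0$ and a morphism $g_t\colon X_t\rightarrow M_1$. We define a representation $M'$ of $W'=W\oplus kT$. Put $M'_0=M_0$, and let $M'_1$ be the pushout of the inclusion $\bigoplus_t X_t\rightarrow\bigoplus_t M_0$ along $(g_t)\colon\bigoplus_t X_t\rightarrow M_1$. So there is an exact sequence
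\begin{equation}\label{equ:push}
0\longrightarrow M_1\longrightarrow M'_1\longrightarrow\bigoplus_{t\in T}M_0/X_t\longrightarrow0.
\end{equation}
The space $W$ acts as before, and $t$ acts through the $t$-th summand of $\bigoplus_tM_0$. By construction, we have
\begin{equation}\label{equ:t}
t|_{X_t}=g_t\quad\mbox{and}\quad\Ker t=\Ker g_t.
\end{equation}

\begin{prop}\label{prop:adjoin}
The representation $M'$ of $W'$ is admissible.
\end{prop}

\begin{proof}
The object $M'_1$ is admissible by (\ref{equ:push}) and Lemma \ref{lem:adm}. Let $\sigma=(V,U)$ be stable over $W'$. Write $\sigma=\sigma_0+\sum_{t\in T_0}\alpha_t\otimes t$, where $\sigma_0$ is a pencil over $W$, the set $T_0\subseteq T$ is finite, and $\alpha_t\colon V\rightarrow U$ are linear maps. Let $V'$ be the kernel of $\alpha=(\alpha_t)\colon V\rightarrow U^{T_0}$. The subpencil $\rho=(V',U)$ of $\sigma$ is a pencil over $W$. So $\sigma(M')$ restricts to $\rho(M)\colon V'\otimes M_0\rightarrow U\otimes M_1$, and induces
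\[
f\colon (V/V')\otimes M_0\longrightarrow\bigoplus_{t\in T}U\otimes(M_0/X_t).
\]
The snake lemma gives an exact sequence
\begin{equation}\label{equ:six}
0\rightarrow K_\rho(M)\rightarrow K_\sigma(M')\rightarrow\Ker f\rightarrow C_\rho(M)\rightarrow C_\sigma(M')\rightarrow\Cok f\rightarrow0.
\end{equation}

We first consider $f$. It is the monomorphism into $U^{T_0}\otimes M_0$ given by $\alpha$, followed by the projection modulo the coherent subobject $X=\bigoplus_{t\in T_0}U\otimes X_t$. Let $h\colon X\rightarrow(\Cok\alpha)\otimes M_0$ be the canonical morphism. Then
\[
\Ker f\simeq\Ker h\quad\mbox{and}\quad\Cok f\simeq\Cok h\oplus\bigoplus_{t\notin T_0}U\otimes(M_0/X_t).
\]
Hence $\Ker f$ is coherent and $\Cok f$ is admissible.

Next we consider $\rho$. By Lemma \ref{lem:delete}, some quotient $\tau=(V',U/U')$ is semistable over $W$. Since $M$ is divisible, $K_\tau(M)$ is coherent and there is an exact sequence
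\[
0\longrightarrow K_\rho(M)\longrightarrow K_\tau(M)\longrightarrow U'\otimes M_1\longrightarrow C_\rho(M)\longrightarrow0.
\]
Hence $K_\rho(M)$ is coherent and $C_\rho(M)$ is admissible.

It follows that the middle morphism in (\ref{equ:six}) has a coherent kernel and an admissible cokernel. Therefore $K_\sigma(M')$ is coherent and $C_\sigma(M')$ is admissible.
\end{proof}

\subsection{Removing cokernels}

Let $\sigma=(V,U)$ be a stable pencil over $W$, and write $\Delta=\Delta_\sigma$. Its transpose $U^*\rightarrow W\otimes V^*$ is a map of right $\Delta$-spaces. It is injective, for a nonzero element $\varphi$ of the kernel would give a subpencil $(V,\Ker\varphi)$ of defect one.

For a $\Delta$-object $Y$, let $F(Y)$ be the representation with $F(Y)_0=V^*\otimes_\Delta Y$ and $F(Y)_1=W\otimes F(Y)_0$, whose structure morphism is the identity. By the transpose, we view $U^*\otimes_\Delta Y$ as a subobject of $F(Y)_1$. We set
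\[
N_\sigma(Y)=F(Y)/(0,\,U^*\otimes_\Delta Y).
\]
Both components of $N_\sigma(Y)$ are coproducts of copies of $Y$. Tensoring with the element $\mathrm{Id}_V\in V\otimes V^*$ defines a morphism of $\Delta$-objects
\[
\eta_Y\colon Y\longrightarrow V\otimes V^*\otimes_\Delta Y=V\otimes N_\sigma(Y)_0.
\]

\begin{lem}\label{lem:cell}
Let $\tau$ be a stable pencil. Then $C_\tau(N_\sigma(Y))$ is a coproduct of copies of $Y$. If $\tau\not\simeq\sigma$, then $K_\tau(N_\sigma(Y))=0$. The morphism $\eta_Y$ identifies $Y$ with $K_\sigma(N_\sigma(Y))$.
\end{lem}

\begin{proof}
Write $\tau=(V',U')$. The morphism $\tau(N_\sigma(Y))$ arises by applying the exact functor $-\otimes_\Delta Y$ to the map
\[
\Hom_k(V,V')\longrightarrow\Hom_k(V,U'\otimes W)\big/\{(g\otimes W)\sigma\mid g\in\Hom_k(U,U')\}
\]
which sends $f$ to the class of $\tau f$. The map $g$ is determined by $(g\otimes W)\sigma$, as the transpose is injective. So the kernel is $\Hom(\sigma,\tau)$. It is zero for $\tau\not\simeq\sigma$, and has the $\Delta$-basis $\mathrm{Id}_V$ for $\tau=\sigma$.
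\end{proof}

\begin{lem}\label{lem:attach}
Let $M$ be a representation of $W$. Let $B$ be a $\Delta$-object containing $B_0=V\otimes M_0$, and let $\beta\colon B\rightarrow U\otimes M_1$ be a morphism of $\Delta$-objects extending $\sigma(M)$. Put $Y=B/B_0$. Then there is an exact sequence of representations
\[
0\longrightarrow M\longrightarrow \widetilde M\longrightarrow N_\sigma(Y)\longrightarrow0
\]
and a morphism $\theta\colon B\rightarrow V\otimes \widetilde M_0$ of $\Delta$-objects, such that $\theta$ is the inclusion on $B_0$, induces $\eta_Y$ on $Y$, and satisfies $\sigma(\widetilde M)\theta=\beta$.
\end{lem}

\begin{proof}
Consider the subrepresentation $Z=F(B_0)+(0,U^*\otimes_\Delta B)$ of $F(B)$. We have $F(B)/Z=N_\sigma(Y)$. Since $U^*$ is a direct summand of the $\Delta$-space $W\otimes V^*$, the two summands of $Z$ intersect in $(0,U^*\otimes_\Delta B_0)$.

The evaluation $V^*\otimes_\Delta V\otimes M_0\rightarrow M_0$ extends uniquely to a morphism $F(B_0)\rightarrow M$. Applying $\beta$ and then evaluating gives a morphism $U^*\otimes_\Delta B\rightarrow M_1$. The two agree on $U^*\otimes_\Delta B_0$, because $\beta$ extends $\sigma(M)$. So they define a morphism $Z\rightarrow M$. Let $\widetilde M$ be the pushout of $Z\subseteq F(B)$ along it.

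Let $\theta$ be $\eta_B$ followed by $V\otimes F(B)_0\rightarrow V\otimes \widetilde M_0$. Its first two properties are clear. The composite $\sigma(F(B))\eta_B$ is tensoring with $\sigma\in U\otimes W\otimes V^*$, which is the image of $\mathrm{Id}_U\in U\otimes U^*$. So this composite is the canonical morphism $B\rightarrow U\otimes U^*\otimes_\Delta B$. Passing to $\widetilde M$ turns it into $\beta$.
\end{proof}

\begin{prop}\label{prop:hull}
Each admissible representation $M$ of $W$ embeds into a divisible representation $\widehat M$ of $W$, in such a way that $K_\sigma(\widehat M)=K_\sigma(M)$ for every stable $\sigma$ for which $K_\sigma(M)$ is relatively injective.
\end{prop}

\begin{proof}
\emph{Step 1.} Fix a stable pencil $\sigma=(V,U)$, and write $K=K_\sigma(M)$ and $C=C_\sigma(M)$. Put $K^+_\sigma=K$ if $K$ is relatively injective, and $K^+_\sigma=\Hom_k(\Delta_\sigma,K)$ otherwise. So $K^+_\sigma$ is a coherent and relatively injective $\Delta_\sigma$-object containing $K$.

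Let $I$ be the image of $\sigma(M)$. Push out the sequence $0\rightarrow K\rightarrow V\otimes M_0\rightarrow I\rightarrow0$ along $K\subseteq K^+_\sigma$. By (\ref{equ:van}) we have $\Ext^2_{\Delta_\sigma}(C,K^+_\sigma)=0$. So the resulting class lifts from $\Ext^1_{\Delta_\sigma}(I,K^+_\sigma)$ to $\Ext^1_{\Delta_\sigma}(U\otimes M_1,K^+_\sigma)$. We obtain a $\Delta_\sigma$-object $B_\sigma\supseteq V\otimes M_0$ and an epimorphism $\beta_\sigma\colon B_\sigma\rightarrow U\otimes M_1$ with kernel $K_\sigma^+$, which extends $\sigma(M)$. For $Y_\sigma=B_\sigma/(V\otimes M_0)$, there is an exact sequence
\begin{equation}\label{equ:Y}
0\longrightarrow K\longrightarrow K^+_\sigma\longrightarrow Y_\sigma\longrightarrow C\longrightarrow0.
\end{equation}
In particular, $Y_\sigma$ is admissible.

\emph{Step 2.} Let $\sigma$ run through a set of representatives of the stable pencils. Take the coproduct of the sequences given by Lemma \ref{lem:attach}, and push it out along the codiagonal of $M$. This yields an exact sequence
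\[
0\longrightarrow M\longrightarrow M^+\longrightarrow N\longrightarrow0,\qquad N=\bigoplus_\sigma N_\sigma(Y_\sigma).
\]
By Lemmas \ref{lem:adm} and \ref{lem:cell}, the objects $N_0$, $N_1$ and $C_\sigma(N)$ are admissible, and $K_\sigma(N)=Y_\sigma$. So for each $\sigma$, with $K$ and $C$ as in Step 1, the six-term sequence reads
\[
0\longrightarrow K\longrightarrow K_\sigma(M^+)\longrightarrow Y_\sigma\longrightarrow C\longrightarrow C_\sigma(M^+)\longrightarrow C_\sigma(N)\longrightarrow0.
\]
The morphism $\theta$ of Lemma \ref{lem:attach} maps (\ref{equ:Y}) to the first four terms of this sequence, and acts as the identity on $K$, $Y_\sigma$ and $C$. We infer that $K_\sigma(M^+)\simeq K^+_\sigma$ as $\Delta_\sigma$-objects containing $K$, that $C_\sigma(M)\rightarrow C_\sigma(M^+)$ is zero, and that $C_\sigma(M^+)\simeq C_\sigma(N)$. In particular, $M^+$ is admissible.

\emph{Step 3.} Let $\widehat M$ be the union of $M\subseteq M^+\subseteq M^{++}\subseteq\cdots$. Its components are admissible by Lemma \ref{lem:adm}(3). The functors $K_\sigma$ and $C_\sigma$ commute with this colimit. The kernels do not change after the first step, and all transition morphisms between the cokernels vanish. Hence $K_\sigma(\widehat M)\simeq K^+_\sigma$ and $C_\sigma(\widehat M)=0$.
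\end{proof}

\subsection{Passing to the limit}

We regard an object $E$ with a linear map $W\rightarrow\End_\cG(E)$ as a representation with both components equal to $E$.

\begin{thm}\label{thm:E}
There exist a nonzero object $E\in\cG$, a vector space $W$ with a distinguished element $1$, and a linear map $W\rightarrow\End_\cG(E)$ sending $1$ to $\mathrm{Id}_E$, with the following properties.
\begin{enumerate}
\item[(E1)] $E$ satisfies {\rm (A1)}, and each coherent object embeds into $E$.
\item[(E2)] For each semistable pencil $\sigma$ over $W$, the morphism $\sigma(E)$ is an epimorphism with coherent kernel.
\item[(E3)] For each coherent $X\subseteq E$ and each $g\colon X\rightarrow E$, there is $t\in W$ acting as an epimorphism with $t|_X=g$ and $\Ker t=\Ker g$.
\item[(E4)] Each pencil over $W$ of positive defect has a subpencil from which, by adding one row, we obtain a stable pencil $\sigma$ with $\sigma(E)$ invertible.
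\item[(E5)] For each coherent $X\subseteq E$, there is $t\in W$ acting as a monomorphism with $t(X)\cap X=0$.
\end{enumerate}
\end{thm}

\begin{proof}
We define spaces $W^0\subseteq W^1\subseteq\cdots$ and a divisible representation $M^m$ of each $W^m$. Let $W^0=k\cdot1$. Let $M^0_0=M^0_1$ be the coproduct of the objects in a skeleton of $\cA$, with $1$ acting as the identity. A semistable pencil over $W^0$ is an invertible scalar matrix, so $M^0$ is divisible.

Given $M^m$, let $T^m$ be the set of all triples $t=(X_t,g_t,j)$, where $X_t\subseteq M^m_0$ is coherent, $g_t\colon X_t\rightarrow M^m_1$ is a morphism, and $j\in\mathbb{N}$. Put $W^{m+1}=W^m\oplus kT^m$. By Proposition \ref{prop:adjoin}, the representation $(M^m)'$ of $W^{m+1}$ is admissible. We embed it into a divisible representation $M^{m+1}$ by Proposition \ref{prop:hull}. Let $W$ be the union of the $W^m$, and let $M$ be the colimit of the $M^m$.

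Let $\sigma$ be stable over $W^m$. Then $K_\sigma((M^m)')=K_\sigma(M^m)$ is relatively injective, so it equals $K_\sigma(M^{m+1})$. It follows that $\sigma(M)$ is an epimorphism with kernel $K_\sigma(M^m)$. For $\sigma=1$, we obtain an isomorphism $M_0\rightarrow M_1$, by which we identify both objects with one object $E$. Each pencil over $W$ is a pencil over some $W^m$, so (E2) holds. Condition (E1) follows from (I2) and the choice of $M^0$.

In (E3), we have $X\subseteq M_0^m$ and $g(X)\subseteq M^m_1$ for some $m$ by (I2). Take $t=(X,g,0)$, and use (\ref{equ:t}). The pencil $t$ is stable with $\Delta_t=k$. Hence its kernel does not change at any later step.

There are infinitely many $t\in T^m$ with $X_t=0$. If $t_1,\dots,t_n$ are distinct such elements, then
\begin{equation}\label{equ:fresh}
(t_1,\dots,t_n)\colon (M^m_0)^n\longrightarrow (M^m)'_1/M^m_1
\end{equation}
is a monomorphism by (\ref{equ:push}). Given a pencil of positive defect over $W^m$, we use these elements as the new row in Lemma \ref{lem:add}. The resulting stable pencil $\sigma$ satisfies $K_\sigma((M^m)')=0$. This kernel stays zero, which proves (E4). For (E5), choose $m$ with $X\subseteq M^m_0$ and $t\in T^m$ with $X_t=0$. Then $t$ is a monomorphism on $E$. Since $1$ maps $X$ into $M^m_1$, we have $t(X)\cap X=0$ by (\ref{equ:fresh}).
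\end{proof}

\section{The ring of operators}

In this section, we fix $E$ and $W$ as in Theorem \ref{thm:E}. We produce a B\'ezout domain inside $\End_\cG(E)$ and determine its torsion modules.

\subsection{Rational operators}

We view scalar matrices as pencils over $k\cdot 1\subseteq W$. Let $S$ be the set of endomorphisms of $E$ of the form
\begin{equation}\label{equ:rat}
a=u\,\sigma(E)^{-1}v,
\end{equation}
where $\sigma$ is a semistable matrix over $W$ with $\sigma(E)$ invertible, $u$ is a scalar row and $v$ is a scalar column. For two such expressions and $w\in W$, the matrices
\[
\begin{pmatrix}\sigma&0\\0&\sigma'\end{pmatrix},\qquad
\begin{pmatrix}\sigma&-vu'\\0&\sigma'\end{pmatrix},\qquad
\begin{pmatrix}1&-w\\0&1\end{pmatrix}
\]
are semistable and act invertibly. They show that $S$ is a subalgebra of $\End_\cG(E)$ containing the image of $W$.

\begin{lem}\label{lem:domain}
Each nonzero element of $S$ is an epimorphism with coherent kernel. In particular, $S$ is a domain.
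\end{lem}

\begin{proof}
Let $a$ be as in (\ref{equ:rat}) with $\sigma=(V,U)$, and consider the pencil
\[
\tau=\begin{pmatrix}\sigma&v\\u&0\end{pmatrix}=(V\oplus k,\,U\oplus k).
\]
Eliminating the invertible block shows that $C_\tau(E)\simeq\Cok a$, and that the projection to the last coordinate identifies $K_\tau(E)$ with $\Ker a$. If $\tau$ is semistable, we are done by (E2).

Otherwise, $\tau$ has a subpencil $\tau'=(V',U')$ of positive defect. We claim that $a=0$. Let $V''=V'\cap V$, and let $U''$ be the projection of $U'$ to $U$. Then $\sigma''=(V'',U'')$ is a subpencil of $\sigma$, and
\[
\dim V''\geq\dim V'-1\geq\dim U'\geq\dim U''\geq\dim V''.
\]
So equality holds throughout. In particular, $\sigma''$ is semistable. The morphism $\sigma''(E)$ is an epimorphism by (E2), and a monomorphism as a restriction of $\sigma(E)$. Since $U'\rightarrow U''$ is bijective, $\tau'(E)$ restricts to an isomorphism $V''\otimes E\rightarrow U'\otimes E$. Hence $K_{\tau'}(E)$ projects onto $(V'/V'')\otimes E=E$, which is the last coordinate. As $K_{\tau'}(E)\subseteq K_\tau(E)$, we conclude that $\Ker a=E$.
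\end{proof}

\begin{lem}\label{lem:ore}
We have $aS\cap a'S\neq0$ for all nonzero $a,a'\in S$.
\end{lem}

\begin{proof}
Write $a$ and $a'$ as in (\ref{equ:rat}), with matrices $\sigma$ and $\sigma'$ of sizes $n$ and $n'$. Consider the linear system
\[
\sigma x=vy,\qquad\sigma'x'=v'y',\qquad ux=u'x'.
\]
It has $n+n'+2$ unknowns and $n+n'+1$ equations, so its matrix is a pencil of defect one. Apply (E4), and take the column of the inverse matrix that corresponds to the added row. This column is nonzero, has entries in $S$, and is annihilated by the subpencil. So the system has a nonzero solution $(x,x',y,y')$ with entries in $S$. Since $y$ and $y'$ determine $x$ and $x'$, they are not both zero. We have $ay=a'y'$, and this element is nonzero by Lemma \ref{lem:domain}.
\end{proof}

\subsection{The B\'ezout property}

We now enlarge $S$ by allowing division wherever it makes sense on $E$. Put
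\[
R=\{r\in\End_\cG(E)\mid rb\in S\mbox{ for some nonzero }b\in S\}.
\]
By Lemma \ref{lem:ore}, any two elements $r,r'$ of $R$ admit a common $b$. So $R$ is closed under sums. The same lemma gives $c,c'\in S$ with $c\neq0$ and $(rb)c=bc'$. Then $r'r(bc)=(r'b)c'\in S$. Hence $R$ is a $k$-algebra containing $S$.

\begin{lem}\label{lem:div}
Let $r\in R$ be nonzero. Then $r$ is an epimorphism with coherent kernel, and $Rr=\{s\in R\mid s\mbox{ vanishes on }\Ker r\}$.
\end{lem}

\begin{proof}
Choose a nonzero $b\in S$ with $rb\in S$. As $b$ is an epimorphism, $rb$ is nonzero. By Lemma \ref{lem:domain}, $r$ is an epimorphism, and $\Ker r=b(\Ker(rb))$ is coherent by (E1). If $s\in R$ vanishes on $\Ker r$, then $s=qr$ with $q\in\End_\cG(E)$. We may assume $sb\in S$. Then $q(rb)=sb$ shows that $q\in R$.
\end{proof}

\begin{prop}\label{prop:bezout}
The algebra $R$ is a simple B\'ezout domain.
\end{prop}

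\begin{proof}
By Lemma \ref{lem:div}, $R$ is a domain.

\emph{Step 1.} Let $r,s\in R$ be nonzero, and put $X=\Ker r\cap\Ker s$. By (E3) with $g=0$, there is a nonzero $t\in R$ with kernel $X$. We claim that
\begin{equation}\label{equ:gcd}
Rr+Rs=Rt.
\end{equation}
Both $r$ and $s$ lie in $Rt$ by Lemma \ref{lem:div}. The restriction of $t$ to $\Ker r$ factors through $(\Ker r)/X$, which $s$ identifies with a coherent subobject of $E$. So (E3) gives $q\in R$ such that $t-qs$ vanishes on $\Ker r$. Then $t-qs\in Rr$, proving the claim. Hence finitely generated left ideals are principal.

\emph{Step 2.} Let $a,b\in R$ be nonzero. Each has a nonzero right multiple in $S$. So by Lemma \ref{lem:ore}, we have $ac+bd=0$ with $c,d\in R$ nonzero. After cancelling a generator of $Rc+Rd$ on the right, we may assume $Rc+Rd=R$. The left module
\[
L=\{(p,q)\in R^2\mid pc+qd=0\}
\]
is then a nonzero direct summand of $R^2$. The first projection embeds it into $R$. By Step 1, it is free on one element $(p_0,q_0)$. Since it is a direct summand, we have $p_0R+q_0R=R$. Writing $(a,b)=h(p_0,q_0)$, we obtain $aR+bR=hR$. Hence finitely generated right ideals are principal.

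\emph{Step 3.} Let $r\in R$ be nonzero, and choose $t$ as in (E5) for $X=\Ker r$. Then $\Ker r\cap\Ker(rt)=0$. By (\ref{equ:gcd}) and Lemma \ref{lem:div}, we have $Rr+Rrt=R$. So $R$ is simple.
\end{proof}

A module is \emph{torsion} if each of its elements has a nonzero annihilator. Recall that $R\tors$ denotes the category of finitely presented torsion left modules.

\begin{prop}\label{prop:dual}
The functor $H=\Hom_\cG(-,E)$ induces a $k$-linear equivalence $\cA^{\mathrm{op}}\rightarrow R\tors$.
\end{prop}

\begin{proof}
The ring $R$ acts on $H(X)$ by composition. By (E1), we may regard each $X\in\cA$ as a subobject of $E$, with inclusion $i$. By (E3), each morphism $X\rightarrow E$ has the form $ri$ with $r\in R$. This shows that $H$ is exact on $\cA$, and that $i$ generates $H(X)$. By (E3) again, $X=\Ker t$ for some nonzero $t\in R$. Lemma \ref{lem:div} yields
\begin{equation}\label{equ:cyclic}
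H(\Ker t)\simeq R/Rt\quad\mbox{for every nonzero }t\in R.
\end{equation}
So $H(X)$ is finitely presented. It is torsion, since the image of any $X\rightarrow E$ is coherent, and is thus the kernel of a nonzero element of $R$.

The functor is faithful, because $i$ is a monomorphism. Let $\varphi\colon H(X)\rightarrow H(Y)$ be $R$-linear. Then $t\varphi(i)=\varphi(ti)=0$. So $\varphi(i)=if$ for some $f\colon Y\rightarrow X$, and therefore $\varphi=H(f)$. Hence $H$ is full.

By (\ref{equ:cyclic}), each finitely generated torsion module is a quotient of some $H(X)$. It follows that each module in $R\tors$ is the cokernel of some $H(f)$. By exactness, it is isomorphic to $H(\Ker f)$.
\end{proof}

\section{Hereditary categories as torsion categories}

In this section, we prove the main results and apply them.

\subsection{The abelian case}

Let $R$ be any B\'ezout domain. We recall some standard facts from \cite{Co}. The ring $R$ is left and right Ore, so it has a skew field of fractions $Q$. Finitely generated submodules of free modules are free. Hence the finitely presented left modules form a hereditary abelian category $R\fmod$. Its subcategory $R\tors$ is the kernel of the exact functor $Q\otimes_R-$, and is thus a Serre subcategory. Its objects are the cokernels of the square matrices over $R$ that are invertible over $Q$. It follows that $\Ext^1_R(-,R)$ is a duality between $R\tors$ and $R^{\mathrm{op}}\tors$.

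\begin{thm}\label{thm:A}
For an essentially small $k$-linear abelian category $\cH$, the following conditions are equivalent:
\begin{enumerate}
\item $\cH$ is hereditary.
\item There is a $k$-linear equivalence $\cH\simeq R\tors$, where the $k$-algebra $R$ is a simple B\'ezout domain.
\item $\cH$ is equivalent to a Serre subcategory of a hereditary abelian category with enough projective objects.
\end{enumerate}
In {\rm (2)}, all left ideals of $R$ are principal if and only if all objects of $\cH$ are noetherian. All right ideals of $R$ are principal if and only if all objects of $\cH$ are artinian.
\end{thm}

\begin{proof}
For ``$(1)\Rightarrow(2)$'', we take $R=k$ if $\cH=0$. Otherwise, we apply Propositions \ref{prop:bezout} and \ref{prop:dual} to $\cA=\cH^{\mathrm{op}}$. The inclusion $R\tors\subseteq R\fmod$ gives ``$(2)\Rightarrow(3)$''. Under (3), the groups $\Ext^1_\cH$ can be computed in the ambient category. So each functor $\Ext^1_\cH(X,-)$ is right exact, which implies (1).

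If $R$ is left noetherian, then the objects of $R\tors$ are noetherian. Conversely, a chain of finitely generated left ideals containing a nonzero element $r$ gives a chain of subobjects of $R/Rr$ in $R\tors$. If all such ascending chains stabilize, then every left ideal is finitely generated, and hence principal. The statement on right ideals follows by the duality $\Ext^1_R(-,R)$.
\end{proof}

A \emph{length category} is an essentially small abelian category in which all objects have finite length. By a \emph{principal ideal domain}, we mean a domain in which all left ideals and all right ideals are principal. Unless it is a skew field, its finitely presented torsion modules are exactly its modules of finite length. So Theorem \ref{thm:A} has the following consequence.

\begin{cor}\label{cor:pid}
A nonzero $k$-linear length category is hereditary if and only if it is $k$-linearly equivalent to the category of all finite length modules over a $k$-algebra which is a simple principal ideal domain. \hfill $\square$
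\end{cor}

\begin{exm}
(1) Let $A$ be a finite dimensional hereditary $k$-algebra. There is a simple principal ideal domain whose finite length modules form a category equivalent to $A\fmod$. For instance, the path algebra of type $E_8$ gives one with exactly $8$ simple modules and $120$ indecomposable modules of finite length.

(2) Apply Corollary \ref{cor:pid} to the finite dimensional nilpotent representations of an arbitrary nonempty quiver. We see that every such quiver, with any set of vertices and arrows, is the Ext-quiver of a simple principal ideal domain.

(3) Let $\mathbb{X}$ be a smooth projective curve or a weighted projective line. The coherent sheaves on $\mathbb{X}$ form the category of finitely generated torsion modules over a simple B\'ezout domain in which all left ideals are principal. Vector bundles thus become torsion modules too. This domain is not right noetherian; compare the examples in \cite{CS}.
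\end{exm}

\subsection{The triangulated case}

By \cite[Theorem 2.3]{CR}, a triangulated category $\cD$ is hereditary if and only if it has a full additive subcategory $\cH$ such that $\Hom_\cD(\cH,\cH[m])=0$ for $m<0$, and each object of $\cD$ is a finite direct sum of shifts of objects of $\cH$. In this case, $\cH$ is hereditary abelian and $\cD$ is triangle equivalent to $\mathbf{D}^b(\cH)$. This is \cite[Corollary 1.2]{Hu}; for algebraic $\cD$, see \cite[Theorem 3.3]{CR}.

We write $R\proj$ for the category of finitely generated projective left modules. A ring is \emph{left semihereditary} if its finitely generated left ideals are projective. For such a ring, $R\fmod$ is hereditary abelian and $\mathbf{K}^b(R\proj)\simeq\mathbf{D}^b(R\fmod)$.

\begin{thm}\label{thm:B}
For an essentially small $k$-linear triangulated category $\cD$, the following conditions are equivalent:
\begin{enumerate}
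\item $\cD$ is hereditary.
\item There is a $k$-algebra $R$, which is a simple B\'ezout domain with skew field of fractions $Q$, such that $\cD$ is triangle equivalent to the kernel of
\[
Q\otimes_R-\colon\mathbf{K}^b(R\proj)\longrightarrow\mathbf{D}^b(Q\fmod).
\]
\item $\cD$ is triangle equivalent to a thick subcategory of $\mathbf{K}^b(R\proj)$ for some left semihereditary ring $R$.
\end{enumerate}
\end{thm}

\begin{proof}
Assume (1). By the results just recalled and Theorem \ref{thm:A}, we have a triangle equivalence $\cD\simeq\mathbf{D}^b(R\tors)$ with $R$ as required. The inclusion $R\tors\subseteq R\fmod$ preserves $\Hom$ and $\Ext^1$, and the higher extension groups vanish on both sides. So $\mathbf{D}^b(R\tors)\rightarrow\mathbf{D}^b(R\fmod)$ is fully faithful. Its essential image consists of the complexes with torsion cohomology. As $Q$ is flat over $R$, this proves (2).

Clearly (2) implies (3). Assume (3), and view $\cD$ inside $\mathbf{D}^b(R\fmod)$. Each complex is the direct sum of its shifted cohomology modules, and $\cD$ is closed under direct summands. So $\cH=\cD\cap R\fmod$ satisfies the condition recalled above, and (1) holds.
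\end{proof}

Suppose that each object of $\cD$ is a finite direct sum of indecomposable objects, and that $\cD$ is a \emph{block}: it is nonzero and not a product of two nonzero triangulated categories. A \emph{path} is a finite sequence of indecomposable objects $X_i$ such that, at each step, $\Hom_\cD(X_{i-1},X_i)\neq0$ or $X_i=X_{i-1}[1]$. By \cite[Theorem 5.1]{CR}, the block $\cD$ is hereditary exactly when some indecomposable object $X$ admits no path from $X[1]$ to $X$. We obtain a ring-theoretic meaning of this condition.

\begin{cor}
Let $\cD$ be an essentially small $k$-linear block as above. Some indecomposable object $X$ admits no path from $X[1]$ to $X$ if and only if $\cD$ is triangle equivalent to the category of perfect complexes with torsion cohomology over a B\'ezout domain. \hfill $\square$
\end{cor}

In the same way, Theorem \ref{thm:B} shows that a finite dimensional algebra $A$ is piecewise hereditary if and only if $\mathbf{D}^b(A\fmod)$ has this form.

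\subsection{Two examples}

Our first example shows that the ground field cannot simply be dropped from Theorem \ref{thm:A}.

\begin{exm}
The category $\cH=\mathbb{F}_2\fmod\times\mathbb{F}_3\fmod$ is semisimple. Suppose that $\cH\simeq R\tors$ for a B\'ezout domain $R$. No prime number annihilates $\cH$, so $R$ has characteristic zero. Then $R/36R$ lies in $R\tors$, and is therefore annihilated by $6$. So $6\in36R$, and $6$ is invertible in $R$. This is impossible, because $6$ annihilates the nonzero category $\cH$.
\end{exm}

We do not know whether the implications ``$(1)\Rightarrow(3)$'' in Theorems \ref{thm:A} and \ref{thm:B} hold without a ground field.

The second example shows that hereditary rings do not suffice, even if one asks only for an embedding and allows arbitrary modules.

\begin{exm}\label{exm:sharp}
Let $O=\bigcup_{n\geq0}k[x_n]$ with $x_n=x_{n+1}^2$. This is a commutative B\'ezout domain, so $\cH=O\fmod$ is hereditary. We claim that there is no fully faithful exact functor $\Phi$, with essential image closed under extensions, from $\cH$ to a hereditary Grothendieck category.

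Suppose that $\Phi$ exists. Put $P=\Phi(O)$, and let $P'\subseteq P$ be the union of the ascending chain $P_n=\Phi(x_nO)$. We have $\Ext^1(P,P)=0$ and $\Ext^2(P/P',P)=0$. Hence $\Ext^1(P',P)=0$. On the other hand, this group contains $\varprojlim^1\Hom(P_n,P)$. The inverse system here is the strictly descending chain of vector spaces $L_n=x_n^{-1}O$. Its $\varprojlim^1$ is the cokernel of $L_0\rightarrow\varprojlim L_0/L_n$. The source of this map has countable dimension and the target does not. So the cokernel is nonzero, a contradiction.
\end{exm}

\end{document}
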